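\documentclass{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Norm}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\idp}{\mathfrak{p}}
\newcommand{\idm}{\mathfrak{m}}
\newcommand{\idP}{\mathfrak{P}}
\newcommand{\idQ}{\mathfrak{Q}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Number Fields with Solvable Galois Groups]
{Lower Bounds for the Distribution of Number Fields with Solvable Galois Groups}
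\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $G$ be a solvable transitive permutation group. Malle predicts that a
  number field has $\gg x^{a(G)}$ extensions with Galois group $G$ and
  discriminant of norm at most $x$. We prove this for all solvable groups with
  abelian Sylow subgroups. For normal extensions with such a group we also
  obtain the predicted power of $\log x$. For an arbitrary solvable group we
  reach at least half of Malle's exponent, and the fraction tends to $1$ as the
  smallest prime divisor of $|G|$ grows. The results are unconditional and hold
  over every number field.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $k$ and a transitive group $1\ne G\le S_n$. For an extension
$K/k$ of degree $n$ we write $\Gal(K/k)=G$ if the Galois group of the normal
closure, acting on the $k$-embeddings of $K$, is permutation isomorphic to $G$.
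With $\Norm$ denoting the absolute norm, the function to be studied is
$$Z(k,G;x):=\#\{K\subset\bar k : \Gal(K/k)=G,\ \Norm(d_{K/k})\le x\}.$$
Its expected growth is described by the following invariants.

\begin{definition}
  \begin{enumerate}
  \item The index $\ind(g)$ of $g\in S_n$ is $n$ minus the number of cycles of
    $g$. Equivalently, it is the least number of transpositions with product $g$.
  \item $\ind(G)$ is the least index of an element $1\ne g\in G$, and
    $a(G):=1/\ind(G)$.
  \item A $k$-conjugacy class is an orbit of $\Gal(\bar k/k)$ on the conjugacy
    classes of $G$, where the action is by cyclotomic powers. The number of
    $k$-conjugacy classes of index $\ind(G)$ is called $b(k,G)$.
  \end{enumerate}
\end{definition}

If a prime $p$ divides the order of $g$, then $\ind(g^p)<\ind(g)$. So the
elements of minimal index have prime order.

\begin{conjecture}[Malle \cite{Ma1,Ma2}]\label{con}
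  As $x\to\infty$:
  \begin{enumerate}
  \item $x^{a(G)}\ll Z(k,G;x)\ll_\eps x^{a(G)+\eps}$ for all $\eps>0$.
  \item $Z(k,G;x)\sim c(k,G)\,x^{a(G)}\log(x)^{b(k,G)-1}$ with $c(k,G)>0$.
  \end{enumerate}
\end{conjecture}

The power of the logarithm in (2) is sometimes too small \cite{Kl1}. No
counterexample to (1) is known.

Kl\"uners \cite{Kl3} proved (2) for $C_2\wr H$ under mild conditions on $H$. He
fixes an $H$-extension and varies the quadratic extension on top of it, which
works because the transpositions lie in an abelian normal subgroup. Alberts,
Lemke Oliver, Wang and Wood \cite{ALOWW} have turned this into a general method.
On the side of lower bounds, Alberts \cite{Al2} showed that
$Z(k,G;x)\gg x^{1/\ind(g)}$ if $G$ occurs over $k$ and $g\ne1$ lies in an
abelian normal subgroup; see also \cite{AlOD}. This covers nilpotent groups in
the regular representation, which go back to Kl\"uners and Malle \cite{KlMa}.
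For $A_4\le S_4$ over $\Q$, Loughran and Paterson \cite{LoPa} obtained the lower
bound with the predicted logarithm.

In most of these results the elements of minimal index sit at the top of the
field tower. If they sit at the bottom, the bottom field has to vary, and the
rest of the tower has to be rebuilt over each such field with almost no further
ramification. The class groups of the varying fields obstruct this. Kl\"uners
\cite{Kl2} overcame the problem for dihedral groups of order $2\ell$ over $\Q$.
For the upper bound in (1), which for solvable groups follows from the
$\ell$-torsion conjecture \cite{Al1}, the same class groups are the obstacle.

We prove lower bounds that need no information on class groups. The first main
result, Theorem \ref{thm:A}, says that
$$Z(k,G;x)\gg x^{a(G)}$$
\emph{for every solvable $G$ with abelian Sylow subgroups}, in every transitive
representation. These groups have unbounded derived length. They include the
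groups of squarefree order and the affine groups $\mathrm{AGL}_1(q)$. If all
elements of minimal index have the same order, for instance if $G$ is regular,
we get the full predicted order of magnitude $x^{a(G)}\log(x)^{b(k,G)-1}$ as a
lower bound. Corollaries \ref{cor:regular} and \ref{cor:cyclic} give Malle's
exponent for further groups, among them all metacyclic groups.

The second main result, Theorem \ref{thm:all}, applies to \emph{every solvable
$G$}. If $p$ is the smallest prime divisor of $|G|$, then
$$Z(k,G;x)\gg x^{\theta a(G)}\log(x)^{-C},\qquad
\theta=\max\Bigl\{\frac12,\Bigl(1-\frac1p\Bigr)\Bigl(1-\frac2p\Bigr)\Bigr\}.$$
For this we extend Alberts' bound, up to logarithms, from abelian normal
subgroups to metabelian normal $\ell$-subgroups. We do not reach $\theta=1$ for
all solvable groups, and we prove no upper bounds.

Several ideas are borrowed. Proposition \ref{prop:layer} develops the use of
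fixed split primes in \cite{Kl2}. The pairs of primes in Lemma \ref{lem:pairs}
follow a pigeonhole argument from the work of Shafarevich and Neukirch on
embedding problems, and Lemma \ref{lem:ramsey} is a variant of Shafarevich's
shrinking process; see \cite[Chapter IX]{NSW}. Small auxiliary primes are
supplied by a theorem of Lemke Oliver and Smith \cite{LOS}.

\section{Duality theorems and the Chebotarev theorem}

Here we fix notation and state the tools that we quote. Put
$\Gamma:=\Gal(\bar k/k)$. For a place $v$ we write $I_v\le\Gamma_v\le\Gamma$ for
an inertia and a decomposition group. All homomorphisms and cochains are
continuous, and $\partial$ is the coboundary operator. For a finite
$\Gamma$-module $M$ let $M^*:=\Hom(M,\bar k^\times)$. All estimates are for
sufficiently large $x$ or $y$, and constants may depend on all other fixed data.

For a homomorphism $\varphi:\Gamma\to S_n$ let $D(\varphi)$ be the norm of the
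discriminant of the associated \'etale algebra. The exponent of a prime $\idp$
in this discriminant depends only on the conjugacy class of $\varphi|_{I_\idp}$
and is bounded in terms of $k$ and $n$. It equals $\ind(g)$ if the ramification
is tame and $\varphi(I_\idp)=\langle g\rangle$. A field determines its normal
closure, so
\begin{equation}\label{eq:Z}
  Z(k,G;x)\ge|\Aut(G)|^{-1}\,\#\{\varphi:\Gamma\twoheadrightarrow G : D(\varphi)\le x\}.
\end{equation}

A class in $H^1(\Gamma_v,M)$ is unramified if it vanishes in $H^1(I_v,M)$. For
finite $v$ there are exactly $|M^{\Gamma_v}|$ such classes. Let $\LL=(\LL_v)$ be
a family of subgroups of the $H^1(\Gamma_v,M)$, almost all equal to the
unramified subgroup. Then $\Sel_\LL\le H^1(\Gamma,M)$ is the group of classes
lying in all $\LL_v$, and $\Sel^*_\LL\le H^1(\Gamma,M^*)$ is the group of classes
orthogonal to all $\LL_v$ under the local Tate pairings. The next formula is
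\cite[Theorem 2.19]{DDT}.

\begin{theorem}[Greenberg, Wiles]\label{thm:GW}
  Both groups are finite, and
  $$\frac{|\Sel_\LL|}{|\Sel_\LL^*|}=\frac{|M^\Gamma|}{|(M^*)^\Gamma|}
  \prod_v\frac{|\LL_v|}{|M^{\Gamma_v}|}.$$
\end{theorem}

Let $N$ be a power of a prime $\ell$. Let $T$ be a finite set of places
containing those above $\ell$ and $\infty$, and let $\Pi_T$ be the Galois group
of the maximal extension of $k$ unramified outside $T$. Let $M$ be a finite
$\Pi_T$-module killed by $N$. For $j=2,3$ define
$$Z^j_c(T,M):=\{(z,(c_v)_{v\in T}) : z\in Z^j(\Pi_T,M),\
c_v\in C^{j-1}(\Gamma_v,M),\ z|_{\Gamma_v}=\partial c_v\}.$$
Let $H^j_c(T,M)$ be its quotient by the pairs
$(\partial e,(e|_{\Gamma_v}+\partial b_v))$ with $e\in C^{j-1}(\Pi_T,M)$ and
$b_v\in C^{j-2}(\Gamma_v,M)$. We use global duality in the form of
\cite[\S5.4 and \S5.7]{Nek}. The modification made there at the real places has
no effect in these degrees.

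\begin{theorem}[Poitou, Tate]\label{thm:PT}
  There is a homomorphism $\tr:H^3_c(T,\mu_N)\to\Z/N\Z$ such that
  $$\langle(z,(c_v)),w\rangle:=\tr(z\cup w,(c_v\cup w))$$
  is a perfect pairing $H^2_c(T,M)\times H^1(\Pi_T,M^*)\to\Z/N\Z$ for every $M$.
  For $z=0$ it is, up to sign, the sum of the local Tate pairings of $c_v$ and $w$.
\end{theorem}

Suppose now that $M$ is an abelian normal subgroup of a finite group $U$, and
that $\Pi_T$ acts on it through a homomorphism $\bar\varphi:\Pi_T\to U/M$.
Suppose that $\bar\varphi|_{\Gamma_v}$ lifts to a homomorphism
$\psi_v:\Gamma_v\to U$ for each $v\in T$. Fix a set-theoretic section
$s:U/M\to U$ with $s(1)=1$ and put
\begin{equation}\label{eq:obs}
  z(\gamma,\gamma'):=s(\bar\varphi(\gamma))\,s(\bar\varphi(\gamma'))\,
  s(\bar\varphi(\gamma\gamma'))^{-1},\qquad
  c_v(\gamma):=s(\bar\varphi(\gamma))\,\psi_v(\gamma)^{-1}.
\end{equation}
Then $o:=(z,(c_v))$ lies in $Z^2_c(T,M)$.

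\begin{corollary}\label{cor:lift}
  Let $T_1\subseteq T$ be a set of finite places. Assume that
  $\langle o,w\rangle=0$ for every $w\in H^1(\Pi_T,M^*)$ which is locally trivial
  on $T_1$. Then $\bar\varphi$ lifts to a homomorphism $\varphi:\Pi_T\to U$ such
  that $\varphi|_{\Gamma_v}$ is conjugate to $\psi_v$ for all $v\in T\setminus T_1$.
\end{corollary}
\begin{proof}
  By local duality, these $w$ form the annihilator of the group of classes
  $(0,(\xi_v))$ with $\xi_v=0$ outside $T_1$. By Theorem \ref{thm:PT} the class
  of $o$ lies in that group. Hence $z=\partial e$, and
  $c_v=e|_{\Gamma_v}+\partial b_v$ for $v\notin T_1$. The first equation says that
  $\varphi(\gamma):=e(\gamma)^{-1}s(\bar\varphi(\gamma))$ is a homomorphism. The
  second says that $\varphi|_{\Gamma_v}=b_v^{-1}\psi_vb_v$.
\end{proof}

The analytic input is contained in \cite[Definition 1.8 and Theorem 1.9]{LOS}.

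\begin{theorem}[Lemke Oliver, Smith]\label{thm:LOS}
  Let $d\ge2$ and $0<\eps<1$. There is $c>0$ such that, among the nontrivial
  Galois extensions $K/k$ of degree at most $d$ and absolute discriminant
  $d_K\le Y$, all but $Y^{\eps+o(1)}$ have the following property. For every
  faithful irreducible character $\chi$ of $\Gal(K/k)$ and every
  $u\ge\log(d_K)^{2+d/(2\eps)}$,
  $$\Bigl|\sum_{\Norm(\idp)\le u}\chi(\mathrm{Frob}_\idp)\Bigr|
  \le\frac{u}{\log u}\exp(-c\sqrt{\log u}),$$
  the sum being over unramified primes.
\end{theorem}

\begin{corollary}\label{cor:good}
  Let $S$ be a finite set of places and $d\ge2$. There is a constant $C_1$ such
  that, for large $y$, all but $y^{1/2}$ of the primes of norm in $(y,2y]$ can be
  declared \emph{good} so that the following holds. Let $E/k$ be a Galois
  extension of degree at most $d$ which is unramified outside $S$ and at most $d$
  good primes. Then for every conjugacy class $\mathcal C$ of $\Gal(E/k)$,
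  $$\#\{\idp : \Norm(\idp)\le u,\ \mathrm{Frob}_\idp\in\mathcal C\}
  =\Bigl(\frac{|\mathcal C|}{[E:k]}+o(1)\Bigr)\frac{u}{\log u}$$
  as $y\to\infty$, uniformly in $E$ and in $u\ge\log(y)^{C_1}$.
\end{corollary}
\begin{proof}
  An extension of degree at most $d$ which is unramified outside $S$ and $d$
  primes of norm at most $2y$ has absolute discriminant at most $y^{C_0}$, for
  some constant $C_0\ge1$. Take $Y=y^{C_0}$ and $\eps=1/(4C_0)$ in Theorem
  \ref{thm:LOS}. There are at most $y^{1/3}$ exceptional fields, each ramified in
  at most $C_0$ primes of norm above $y$. Call a prime of norm in $(y,2y]$ good if
  it ramifies in none of them.

  A nontrivial irreducible character $\chi$ of $\Gal(E/k)$ is a faithful
  character of $\Gal(K/k)$ for some $K\subseteq E$. If $K$ is ramified at a good
  prime, it is not exceptional. Otherwise $K$ is one of the finitely many
  extensions of degree at most $d$ unramified outside $S$, and the ordinary
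  Chebotarev theorem applies. In both cases the character sum is $o(u/\log u)$ in
  the stated range. The orthogonality relations finish the proof.
\end{proof}

\section{Abelian normal subgroups}

Let $\ell$ be a prime, $\zeta$ a primitive $\ell$-th root of unity, and
$\omega:\Gamma\to(\Z/\ell\Z)^\times$ the cyclotomic character. If
$\gamma\in\Gamma$ fixes $\zeta$ and $a\in\bar k^\times$, define
$\kappa_a(\gamma)\in\Z/\ell\Z$ by
$\gamma(a^{1/\ell})=\zeta^{\kappa_a(\gamma)}a^{1/\ell}$.

We will use the following construction twice. Let $V$ be a finite
$\Gamma$-module, $\Omega$ a finite $\Gamma$-set, and $t:\Omega\to V[\ell]$ a map
with $\gamma t(\xi)=\omega(\gamma)t(\gamma\xi)$. Then
$$\mu_\ell^\Omega\to V,\qquad(\zeta^{e_\xi})_\xi\mapsto\sum_\xi e_\xi t(\xi)$$
is $\Gamma$-equivariant. Let $F$ be the \'etale $k$-algebra of families
$\alpha=(\alpha_\xi)\in\bar k^\Omega$ with
$\gamma(\alpha_\xi)=\alpha_{\gamma\xi}$. An element $\alpha\in F^\times$ has a
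Kummer cocycle with values in $\mu_\ell^\Omega$, and we denote its image by
$f_\alpha\in Z^1(\Gamma,V)$. If $\alpha$ is an $\ell$-th power in
$F\otimes k_v$, then $f_\alpha|_{\Gamma_v}$ is a coboundary. If $\gamma$ fixes
$\zeta$ and every point of $\Omega$, then
\begin{equation}\label{eq:kummer}
  f_\alpha(\gamma)=\sum_{\xi\in\Omega}\kappa_{\alpha_\xi}(\gamma)\,t(\xi).
\end{equation}

\begin{definition}
  Let $\pi:\Gamma\to U$ be an epimorphism onto a group $U\le S_n$, not
  necessarily transitive. Let $P$ be a normal subgroup of $U$ and $\Sigma$ a
  finite set of places. A \emph{$(P,\Sigma)$-twist} of $\pi$ is a homomorphism
  $\varphi:\Gamma\to U$ such that $\varphi\equiv\pi\bmod P$ and
  $\varphi|_{\Gamma_v}$ is conjugate to $\pi|_{\Gamma_v}$ in $U$ for all $v\in\Sigma$.
\end{definition}

The first proposition is a case of the results of \cite{Al2,AlOD}. The lower
bound has a short proof, which we include.

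\begin{proposition}\label{prop:abelian}
  Let $P$ be abelian. Let $\Omega$ be the set of elements of $P$ of order $\ell$
  and of a given index $i$. Suppose that $\Omega$ has $b\ge1$ orbits under the
  action $\gamma*g:=(\pi(\gamma)g\pi(\gamma)^{-1})^{1/\omega(\gamma)}$. Then $\pi$
  has $\gg x^{1/i}\log(x)^{b-1}$ different $(P,\Sigma)$-twists $\varphi$ with
  $D(\varphi)\le x$.
\end{proposition}
\begin{proof}
  Let $\Gamma$ act on $V=P$ through $\pi$, and let $t$ be the inclusion. Then $F$
  is a product of $b$ number fields. Let $S\supseteq\Sigma$ be a finite set
  containing the places above $\ell$ and $\infty$ and those ramified in $\pi$.
  Choose a modulus $\idm$ of $F$, supported above $S$, such that
  $\alpha\equiv1\bmod\idm$ forces $\alpha$ to be an $\ell$-th power at all places
  above $S$. Consider the integral ideals $(\alpha)$ of $F$ prime to $S$ for which
  $\alpha\equiv1\bmod\idm$ and $N_{F/k}(\alpha)$ generates a squarefree ideal. Each
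  gives a twist $\varphi=f_\alpha\pi$.

  Let $\idp\notin S$, and let $\nu$ be the extension of its valuation to $\bar k$
  which belongs to $\Gamma_\idp$. By \eqref{eq:kummer} there is $\tau\in I_\idp$,
  independent of $\alpha$, such that $\varphi(I_\idp)$ is generated by
  $\varphi(\tau)=\prod_{g\in\Omega}g^{\nu(\alpha_g)}$. The exponents are
  nonnegative integers with sum $\nu(N_{F/k}(\alpha))\le1$. Therefore $\varphi$
  determines the ideal $(\alpha)$, and $D(\varphi)\ll\Norm((\alpha))^i$.

  For a character $\chi$ of the ray class group of $F$ modulo $\idm$, the series
  $$\prod_{\idp\notin S}\Bigl(1+\sum_{N_{F/k}(\idP)=\idp}\chi(\idP)\Norm(\idp)^{-s}\Bigr)$$
  is a product of $b$ Hecke $L$-series and an Euler product which converges
  absolutely for $\Re(s)>1/2$. The average over $\chi$ is the Dirichlet series of
  our ideals. It is holomorphic on $\Re(s)\ge1$ apart from a pole of exact order
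  $b$ at $s=1$. By Delange's Tauberian theorem, $\gg y\log(y)^{b-1}$ of the ideals
  have norm at most $y$.
\end{proof}

The next proposition adds an abelian layer on top of a varying field. The number
$m'$ of new ramified primes does not depend on that field. Two dual Selmer groups
of unknown size occur in the proof, and they cancel.

\begin{proposition}\label{prop:layer}
  Let a finite group $H$ act on a finite abelian $q$-group $A$ such that
  $B:=A/qA$ is irreducible. For every $m$ there is an $m'$ with the following
  property. Let $\varphi:\Gamma\to H$ be any epimorphism, and let $\Gamma$ act on
  $A$ through $\varphi$. Let $S$ be a set of at most $m$ places, including the
  infinite ones, such that for $v\notin S$ the image of $I_v$ in $\Aut(A)$ has
  order prime to $q$. Let $\Sigma$ be a set of $m'$ primes $v\notin S$ with
  $\varphi(\Gamma_v)=1$ and $\Norm(v)\equiv1\bmod|A|$. Then there is
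  $f\in Z^1(\Gamma,A)$ with $f(\ker\varphi)=A$ whose class is locally trivial on
  $S$ and unramified outside $\Sigma$.
\end{proposition}
\begin{proof}
  We define local conditions $\LL$ for $A$ and $\LL'$ for $qA$. Outside
  $S\cup\Sigma$ both consist of the unramified classes, and on $\Sigma$ both
  consist of all classes. For $v\in S$ we put $\LL_v:=0$ and
  $\LL'_v:=H^1(\Gamma_v,qA)$.

  For $v\notin S$ the map $A^{I_v}\to B^{I_v}$ is onto, since the action is
  coprime. Thus $H^1(I_v,qA)\to H^1(I_v,A)$ is injective. It follows that the
  kernel of $\Sel_\LL\to H^1(\Gamma,B)$ lies in the image of $\Sel_{\LL'}$. So the
  image of $\Sel_\LL$ in $H^1(\Gamma,B)$ has at least $|\Sel_\LL|/|\Sel_{\LL'}|$
  elements.

  Let $M$ be $A$ or $qA$. Then $|H^1(\Gamma_v,M)|=|M|^2$ for $v\in\Sigma$, and at
  every place this order is bounded in terms of $k$ and $|A|$. Theorem
  \ref{thm:GW} gives
  $$|\Sel_\LL|\ge c^{-1}|A|^{m'}|\Sel^*_\LL|,\qquad
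  |\Sel_{\LL'}|\le c\,|qA|^{m'}|\Sel^*_{\LL'}|,$$
  where $c$ depends only on $k$, $|A|$ and $m$.

  Multiplication by $q$ is a surjection $A\to qA$ which maps each $\LL_v$ into
  $\LL'_v$. Its transpose $(qA)^*\hookrightarrow A^*$ therefore maps
  $\Sel^*_{\LL'}$ into $\Sel^*_\LL$. By the long exact sequence the kernel has
  order at most $|A|$. Hence $|\Sel^*_{\LL'}|\le|A|\,|\Sel^*_\LL|$, and
  $$|\Sel_\LL|/|\Sel_{\LL'}|\ge c^{-2}|A|^{-1}|B|^{m'}.$$
  Choose $m'$ such that the right side exceeds $|H^1(H,B)|$. Then some class
  $[f]\in\Sel_\LL$ has an image in $H^1(\Gamma,B)$ which is not inflated from $H$.
  So $f(\ker\varphi)$ is a submodule of $A$ with nonzero image in $B$. Since $B$
  is irreducible, $f(\ker\varphi)+qA=A$, and thus $f(\ker\varphi)=A$.
\end{proof}

\section{Metabelian normal subgroups}

This section is devoted to the proof of the following statement.

\begin{proposition}\label{prop:meta}
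  Let $\pi:\Gamma\to U\le S_n$ be an epimorphism and $\Sigma$ a finite set of
  places. Let $g\in U$ have prime order $\ell$, and assume that its normal closure
  $Q$ is a metabelian $\ell$-group. Then for some constant $C$ there are
  $\gg x^{1/\ind(g)}\log(x)^{-C}$ different $(Q,\Sigma)$-twists $\varphi$ of $\pi$
  with $D(\varphi)\le x$.
\end{proposition}

Put $M:=[Q,Q]$ and $V:=Q/M$, and let $\bar\pi$ and $\bar g$ be the reductions of
$\pi$ and $g$ modulo $M$. The group $V$, written additively, is killed by $\ell$
and generated by $\bar g\ne0$ as a $\Gamma$-module. Let $N$ be the exponent of
$Q$. Let $L$ be the fixed field of $\ker\pi$ with $\mu_N$ adjoined, and put
$$\Delta:=\Gal(L/k),\qquad W:=V\rtimes\Delta.$$
The group $W$ acts on $M$ through $(u,\delta)\mapsto u\bar\pi(\delta)\in U/M$ and
on $\mu_N$ through $\Delta$. Hence it acts on $M^*=\Hom(M,\mu_N)$.

We fix some constants. The augmentation ideal of the group ring $(\Z/N\Z)[V^3]$
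is nilpotent, so its $(\lambda+1)$-st power vanishes for some $\lambda$. Let $m$
be a power of $\ell$ such that $N$ divides $\binom mj$ for $1\le j\le\lambda$. By
Ramsey's theorem there is an $r$ with the following property. However the subsets
of $\{1,\dots,r\}$ of size at most $\lambda$ are colored by maps
$Z^1(W,M^*)\to\Z/N\Z$, there is a set $J$ of size $m$ inside which the color of
such a subset depends only on its size. Finally put $h:=\ell^{|\Delta|}$.

Let $S\supseteq\Sigma$ be a finite set containing the places above $\ell$ and
$\infty$ and those ramified in $L$. Let $\idm$ be a $\Delta$-invariant modulus of
$L$, supported above $S$, such that elements congruent to $1$ modulo $\idm$ are
$\ell$-th powers at all places above $S$. Let $L_1$ be its ray class field. We
apply Corollary \ref{cor:good} to $S$ and a constant $d\ge rh$ which bounds the
degrees of the fields $E$ in Lemmas \ref{lem:pairs} and \ref{lem:aux}. Those
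degrees are bounded independently of $y$ and of the primes chosen.

Call a prime $\idP$ of $L$ \emph{suitable} if the prime of $k$ below it is good
and splits completely in $L_1$. For each suitable $\idP$ fix a generator
$\varpi_\idP\equiv1\bmod\idm$. For suitable $\idP,\idQ$ and $\delta\in\Delta$
with $\delta\idP\ne\idQ$, consider the $\ell$-th power residue symbol
$$[\idP,\idQ]_\delta:=\Bigl(\frac{\delta\varpi_\idP}{\idQ}\Bigr)\in\mu_\ell.$$
The generators are local $\ell$-th powers above $\ell$ and $\infty$. So the power
reciprocity law and the Galois equivariance of the symbol give
\begin{equation}\label{eq:rec}
  [\idP,\idQ]_\delta=\Bigl(\frac{\varpi_\idQ}{\delta\idP}\Bigr)
  =\delta\bigl([\idQ,\idP]_{\delta^{-1}}\bigr).
\end{equation}

\begin{lemma}\label{lem:pairs}
  There are $\gg(y/\log y)^{rh}$ sequences of $rh$ suitable primes, lying over
  distinct primes of $k$, which contain $r$ disjoint pairs $\{\idP_i,\idQ_i\}$
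  such that:
  \begin{enumerate}
  \item $[\idP,\idQ]_\delta=1$ for all $\delta$ if $\idP$ and $\idQ$ belong to
    different pairs.
  \item For each $i$ and each $\delta\ne1$, the four symbols $[\idP,\idQ]_\delta$
    with $\idP,\idQ\in\{\idP_i,\idQ_i\}$ are equal.
  \end{enumerate}
\end{lemma}
\begin{proof}
  We choose the primes one after another, in $r$ blocks of length $h$. For a new
  prime $\idQ$ and each earlier prime $\idP$ we require
  $$[\idP,\idQ]_\delta=\begin{cases}[\idP,\idP]_\delta
      &\text{if $\idP$ lies in the same block and $\delta\ne1$,}\\
      1&\text{otherwise.}\end{cases}$$
  Let $E$ be generated over $L_1$ by the $\ell$-th roots of all
  $\delta\varpi_\idP$ with $\idP$ earlier. It is Galois over $k$, of degree at most
  $[L_1:k]\ell^{rh|\Delta|}$. The radicals are independent over $L_1$, because the
  primes $\delta\idP$ are distinct and unramified in $L_1$. So our requirements
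  prescribe one element of $\Gal(E/L_1)$ as the Frobenius of $\idQ$ in $E/L$. By
  Corollary \ref{cor:good} there are $\gg y/\log y$ suitable choices for $\idQ$.

  The vector $([\idP,\idP]_\delta)_{\delta\ne1}$ takes fewer than $h$ values. So
  the $i$-th block contains a prime $\idP_i$ and a later prime $\idQ_i$ with the
  same vector. Three of the four symbols in (2) then agree by construction. For
  the fourth, \eqref{eq:rec} gives
  $$[\idQ_i,\idP_i]_\delta=\delta\bigl([\idP_i,\idQ_i]_{\delta^{-1}}\bigr)
  =\delta\bigl([\idP_i,\idP_i]_{\delta^{-1}}\bigr)=[\idP_i,\idP_i]_\delta.$$
  Property (1) holds by construction if $\idP$ is the earlier prime, and then by
  \eqref{eq:rec} in general.
\end{proof}

Fix such a sequence. Let $T_0$ consist of $S$ and the $2r$ primes of $k$ below
the pairs. For each of these $2r$ primes we take the decomposition group
$\Gamma_v\le\Gal(\bar k/L)$ to belong to the chosen prime of $L$.

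Apply the construction of the previous section with $\Omega=\Delta$, $F=L$ and
$t(\delta)=\omega(\delta)^{-1}\delta\bar g$. Put
$\alpha_i:=\varpi_{\idP_i}/\varpi_{\idQ_i}$ and $f_i:=f_{\alpha_i}$. The cocycle
$f_i$ factors through $\Pi_{T_0}$ and is a coboundary on $\Gamma_v$ for $v\in S$.
By Lemma \ref{lem:pairs}, $\delta\alpha_i$ is a local $\ell$-th power at $\idP_j$
and at $\idQ_j$ unless $\delta=1$ and $i=j$. So for $v$ below the $j$-th pair,
\eqref{eq:kummer} gives
\begin{equation}\label{eq:local}
  f_i|_{\Gamma_v}=0\quad(i\ne j),\qquad f_j|_{\Gamma_v}=\kappa_{\alpha_j}\cdot\bar g,
\end{equation}
and the character $\kappa_{\alpha_j}$ is ramified at $v$.

For $J\subseteq\{1,\dots,r\}$ put $f_J:=\sum_{i\in J}f_i$. We obtain homomorphisms
$$\bar\varphi_J:=f_J\bar\pi:\Gamma\to U/M,\qquad
\rho_J:\Gamma\to W,\quad\gamma\mapsto(f_J(\gamma),\gamma|_L).$$
For $J\ne\emptyset$ the image of $\rho_J$ contains $\bar g$ and maps onto
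$\Delta$, so $\rho_J$ is surjective. Let $M_J$ and $M_J^*$ denote $M$ and $M^*$
with $\Gamma$ acting through $\rho_J$. Our aim is to lift one of the
$\bar\varphi_J$ to $U$. A few small primes remove most of the obstruction.

\begin{lemma}\label{lem:aux}
  There is a set $T_1$ of at most $d$ primes outside $T_0$, each of norm at most
  $\log(y)^{C_1}$, such that the following holds for $T:=T_0\cup T_1$ and all
  $J\ne\emptyset$. Every class in $H^1(\Pi_T,M_J^*)$ which is locally trivial on
  $T_1$ is represented by $w\circ\rho_J$ for some $w\in Z^1(W,M^*)$.
\end{lemma}
\begin{proof}
  The normal $\ell$-subgroup $V$ of $W$ acts trivially on the composition factors
  of $M^*$, so these become trivial modules over $L$. The number of
  $C_\ell$-extensions of $L$ unramified outside $T_0$ is bounded in terms of $L$
  and $|T_0|$, see \cite[Theorem 2]{Kl3}. By inflation and restriction and the long
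  exact sequence, $|H^1(\Pi_{T_0},M_J^*)|$ is therefore bounded.

  Each class in this group restricts to a $\Gamma$-equivariant homomorphism
  $\ker\rho_J\to M_J^*$. Let $E$ be the fixed field of the intersection of the
  kernels of all these homomorphisms, for all $J$. It is Galois over $k$, of
  bounded degree, and unramified outside $T_0$. By Corollary \ref{cor:good} we can
  choose $T_1$ such that the Frobenius elements $\sigma_v$, $v\in T_1$, meet every
  conjugacy class of $\Gal(E/k)$.

  A class $[u]$ as in the statement is unramified on $T_1$, so it lies in
  $H^1(\Pi_{T_0},M_J^*)$. Every $\gamma\in\ker\rho_J$ is conjugate in $\Gal(E/k)$
  to some $\sigma_v$. This $\sigma_v$ lies in $\ker\rho_J$, so local triviality
  gives $u(\sigma_v)=0$, and equivariance gives $u(\gamma)=0$. Hence $[u]$ is
  inflated from $\Gamma/\ker\rho_J=W$.
\end{proof}

For $v\in T$ we define a lift $\psi_{J,v}:\Gamma_v\to U$ of
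$\bar\varphi_J|_{\Gamma_v}$ and elements $u_{i,v}\in V$ as follows.
\begin{itemize}
\item For $v\in S$ choose $u_{i,v}$ with $f_i(\gamma)=u_{i,v}-\gamma u_{i,v}$ on
  $\Gamma_v$. Put $\psi_{J,v}:=a\pi a^{-1}$ with $a=s(\sum_{i\in J}u_{i,v})$.
\item For $v$ below the $j$-th pair put
  $\psi_{J,v}(\gamma):=g^{\kappa_{\alpha_j}(\gamma)}$ if $j\in J$, and
  $\psi_{J,v}:=1$ otherwise. This is a lift by \eqref{eq:local}. Put
  $u_{j,v}:=\bar g$ and $u_{i,v}:=0$ for $i\ne j$.
\item For $v\in T_1$ let $\psi_{J,v}$ be the unramified homomorphism with
  $\sigma_v\mapsto s(f_J(\sigma_v))\pi(\sigma_v)$. Put $u_{i,v}:=f_i(\sigma_v)$.
\end{itemize}
In each case $\psi_{J,v}$ depends on $J$ only through $\sum_{i\in J}u_{i,v}$, and
$\psi_{\emptyset,v}=\pi|_{\Gamma_v}$. Let $o_J=(z_J,(c_{J,v}))\in Z^2_c(T,M_J)$
be given by \eqref{eq:obs}.

\begin{lemma}\label{lem:ramsey}
  There is a set $J$ of size $m$ with $\langle o_J,w\circ\rho_J\rangle=0$ for all
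  $w\in Z^1(W,M^*)$.
\end{lemma}
\begin{proof}
  Fix $w$. The pairing is $\tr\Theta_J$, where
  $$\Theta_J:=\bigl(z_J\cup(w\circ\rho_J),\,(c_{J,v}\cup(w\circ\rho_J))\bigr)
  \in Z^3_c(T,\mu_N).$$
  This group does not depend on $J$. The value of the first component at
  $(\gamma_1,\gamma_2,\gamma_3)$ depends on $J$ only through
  $(f_J(\gamma_1),f_J(\gamma_2),f_J(\gamma_3))$. The value of the $v$-component at
  $(\gamma_1,\gamma_2)$ depends on $J$ only through
  $(f_J(\gamma_1),f_J(\gamma_2),\sum_{i\in J}u_{i,v})$. So every single value of
  $\Theta_J$ has the form $\Phi(\sum_{i\in J}u_i)$, with a map $\Phi:V^3\to\mu_N$
  and elements $u_i\in V^3$ that are independent of $J$.

  Extend $\Phi$ linearly to the group ring $(\Z/N\Z)[V^3]$. The corresponding
  value of
  $$\hat\Theta_I:=\sum_{J\subseteq I}(-1)^{|I\setminus J|}\Theta_J$$
  is $\Phi(\prod_{i\in I}([u_i]-1))$. Hence $\hat\Theta_I=0$ for $|I|>\lambda$.
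  Moreover $\tr\hat\Theta_\emptyset=0$, because the global lift $\pi$ shows that
  the class of $o_\emptyset$ vanishes. M\"obius inversion gives
  $$\langle o_J,w\circ\rho_J\rangle
  =\sum_{I\subseteq J,\ 1\le|I|\le\lambda}\tr\hat\Theta_I.$$
  Color $I$ by the map $w\mapsto\tr\hat\Theta_I$, and take $J$ as in the choice of
  $r$. For each $w$ and $j$, the sets $I\subseteq J$ of size $j$ contribute
  $\binom mj$ equal terms of $\Z/N\Z$. Their sum is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:meta}]
  Take $J$ from Lemma \ref{lem:ramsey}. By Lemma \ref{lem:aux} and Corollary
  \ref{cor:lift}, $\bar\varphi_J$ has a lift $\varphi:\Pi_T\to U$ which is
  conjugate to $\psi_{J,v}$ on $\Gamma_v$ for all $v\in T_0$. It is a
  $(Q,\Sigma)$-twist of $\pi$. Outside $S\cup T_1$ it is ramified exactly at the
  $2m$ primes below the pairs with index in $J$, and there its inertia groups are
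  conjugate to $\langle g\rangle$. So for some constant $C_2$,
  $$D(\varphi)\le y^{2m\ind(g)}\log(y)^{C_2}.$$
  These $2m$ primes are the ramified primes of norm above $y$, so $\varphi$
  determines them. A given $\varphi$ therefore arises from
  $\ll(y/\log y)^{rh-2m}$ of the sequences in Lemma \ref{lem:pairs}, and we obtain
  $\gg(y/\log y)^{2m}$ different twists. Now choose $y$ with
  $y^{2m\ind(g)}=x\log(x)^{-C_2}$.
\end{proof}

\section{Solvable permutation groups}

Two facts from group theory connect the preceding sections with $a(G)$. The first
finds an element of small index in a normal subgroup of nilpotency class at most
$2$. We write $\supp(g)$ for the set of points moved by $g$.

\begin{lemma}\label{lem:index}
  Let $1\ne G\le S_n$ be solvable, let $p$ be the smallest prime divisor of $|G|$,
  and put $\theta:=\max\{1/2,(1-1/p)(1-2/p)\}$. Then there is an element of prime
  order $\ell$ and index at most $\ind(G)/\theta$ whose normal closure is an
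  $\ell$-group of class at most $2$.
\end{lemma}
\begin{proof}
  Let $A$ be a maximal abelian normal subgroup. Let $Y$ be maximal among the
  normal subgroups with $[Y,Y]\le A\le Z(Y)$. Then $Z(Y)=A$. We claim that
  $C_G(Y)=A$. Otherwise let $X/A$ be the last nontrivial term of the derived
  series of $C_G(Y)/A$. Then $XY$ is normal and $[XY,XY]\le A\le Z(XY)$. Also
  $XY\ne Y$, since $X\cap Y=A$. This contradicts the choice of $Y$.

  It suffices to find $1\ne h\in Y$ with $\ind(h)\le\ind(G)/\theta$. Indeed, a
  power of $h$ of prime order then lies in a Sylow subgroup of $Y$, which is normal
  in $G$. Let $g$ have minimal index. If $g\in Y$ we take $h=g$. Otherwise there is
  $f\in Y$ with $u:=g^{-1}g^f\ne1$, where $g^f=f^{-1}gf$. We have $u\in Y$ and
  $\ind(u)\le2\ind(g)$, which settles the case $\theta=1/2$.

  Now let $p\ge3$. The element $t:=u^{-1}u^f$ is central in $Y$, and induction
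  gives $g^{f^i}=gu^it^{i(i-1)/2}$. Put $h:=t$ if $t\ne1$, and $h:=u$ otherwise. A
  point fixed by $g^{f^i}$ and $g^{f^j}$ is fixed by $u^{j-i}t^{(j-i)(j+i-1)/2}$.
  Suppose that a point is fixed by $g^{f^i}$, $g^{f^j}$ and $g^{f^l}$ with
  $0\le i<j<l<p$. If $t=1$, it is fixed by $u^{j-i}$. If $t\ne1$, eliminating $u$
  shows that it is fixed by $t^{(j-i)(l-i)(l-j)/2}$. Both exponents are prime to
  $|G|$, so the point is fixed by $h$.

  Thus every point of $\supp(h)$ is moved by at least $p-2$ of the $p$ conjugates
  $g^{f^i}$, $0\le i<p$. All nontrivial cycles of $g$ have length at least $p$, so
  $$\ind(h)\le|\supp(h)|\le\frac p{p-2}|\supp(g)|
  \le\frac p{p-2}\cdot\frac p{p-1}\ind(g).\qedhere$$
\end{proof}

The second fact describes groups that can be built with Proposition
\ref{prop:layer}.

\begin{definition}\label{def:base}
  Let $\ell$ be a prime. A subgroup $U\le G$ is an \emph{$\ell$-base} of $G$ if
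  there are a normal subgroup $R$ of $G$, of order prime to $\ell$ and with abelian
  Sylow subgroups, and a chain $U=G_0\le\dots\le G_r=G$ with $G_j=A_jG_{j-1}$. Here
  $A_j\le R$ is required to be a $q_j$-group for some prime $q_j$, normalized by
  $G_{j-1}$, such that $A_j/A_j^{q_j}$ is an irreducible $G_{j-1}$-module.
\end{definition}

In particular $G$ is an $\ell$-base of itself.

\begin{lemma}\label{lem:base}
  Let $G$ be solvable of order divisible by $\ell$, with abelian Sylow
  $q$-subgroups for all $q\ne\ell$. Then $G$ has an $\ell$-base with a normal
  $\ell$-subgroup $P\ne1$. If the Sylow $\ell$-subgroups of $G$ are abelian too,
  $P$ can be taken to be one of them.
\end{lemma}
\begin{proof}
  Let $R$ be the largest normal subgroup of order prime to $\ell$. Let $P$ be an
  $\ell$-subgroup such that $RP/R$ is the largest normal $\ell$-subgroup of $G/R$.
  Then $RP/R$ is the Fitting subgroup of the solvable group $G/R$, so it contains
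  its centralizer. Hence $P\ne1$, and $P$ is a Sylow subgroup if the Sylow
  $\ell$-subgroups are abelian.

  We construct the chain downwards from $G$. Let $H\ge P$ be the last group
  constructed. If $P$ is normal in $H$, we stop. Otherwise the Frattini argument
  for the normal subgroup $(R\cap H)P$ gives $H=(R\cap H)N_H(P)$. So $R\cap H$ is
  not contained in the Frattini subgroup $\Phi(H)$. By a theorem of Gasch\"utz
  \cite[III.3.5]{Hu}, a normal subgroup of $H$ which is nilpotent modulo a normal
  subgroup contained in $\Phi(H)$ is itself nilpotent. If the Fitting subgroup $F$
  of $R\cap H$ lay in $\Phi(H)$, then $(R\cap H)/F$ would have trivial Fitting
  subgroup, and so $R\cap H=F\le\Phi(H)$. Hence some maximal subgroup $H'$ of $H$
  does not contain $F$.

  The group $F$ is abelian. Let $A\le F$ be minimal among the normal subgroups of
  $H$ not contained in $H'$. Then $A$ is a $q$-group for a prime $q\ne\ell$, we have
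  $H=AH'$, and $A\cap H'$ is the only maximal $H$-submodule of $A$. A Sylow
  $q$-subgroup of $H$ is abelian and contains $A$, so it acts trivially on $A$. By
  Maschke's theorem $A/A^q$ is semisimple, hence irreducible, under $H$ and
  therefore under $H'$. Finally $[H:H']$ is a power of $q$, so after conjugating
  $H'$ we have $P\le H'$. We continue with $H'$.
\end{proof}

\section{Lower bounds for solvable groups}

We first vary the bottom of the tower by Proposition \ref{prop:abelian} or
\ref{prop:meta}. Then we add the remaining layers by Proposition \ref{prop:layer}.

\begin{theorem}\label{thm:base}
  Let $G\le S_n$ be transitive, and let $U$ be an $\ell$-base of $G$ which occurs
  as a Galois group over $k$. Let $P$ be a normal $\ell$-subgroup of $U$, and let
  $g\in P$ have order $\ell$.
  \begin{enumerate}
  \item If $P$ is abelian, then $Z(k,G;x)\gg x^{1/\ind(g)}\log(x)^{b-1}$. Here $b$
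    is the number of $k$-conjugacy classes of $G$ containing an element of $P$ of
    order $\ell$ and index $\ind(g)$.
  \item If $P$ is metabelian, then $Z(k,G;x)\gg x^{1/\ind(g)}\log(x)^{-C}$ for some $C$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  We use the notation of Definition \ref{def:base}. Fix an epimorphism
  $\pi:\Gamma\to U$, and let $S_0$ consist of the infinite places and those ramified
  in $\pi$. For $j=r,r-1,\dots,1$ in turn, put
  $$S_j:=S_0\cup\Sigma_{j+1}\cup\dots\cup\Sigma_r$$
  and choose a set $\Sigma_j$ of primes $v\notin S_j$ with $\pi(\Gamma_v)=1$ and
  $\Norm(v)\equiv1\bmod|G|$. Its size is the number $m'$ of Proposition
  \ref{prop:layer} for $G_{j-1}$, $A_j$ and $m=|S_j|$. Let $\Sigma$ consist of all
  $\Sigma_j$ and, for each conjugacy class of $U$, one unramified prime whose
  Frobenius under $\pi$ lies in that class.

  Let $\varphi_0$ be a $(P,\Sigma)$-twist of $\pi$. Its image meets every conjugacy
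  class of $U$, so it is surjective. We construct epimorphisms
  $\varphi_j:\Gamma\to G_j$ such that
  \begin{enumerate}
  \item[(a)] $\varphi_j\equiv\varphi_0\bmod R$,
  \item[(b)] $\varphi_j(\Gamma_v)=1$ for $v\in\Sigma_{j+1}\cup\dots\cup\Sigma_r$,
  \item[(c)] $\varphi_j|_{I_v}$ is conjugate to $\varphi_0|_{I_v}$ for finite
    $v\notin\Sigma_1\cup\dots\cup\Sigma_j$.
  \end{enumerate}
  Suppose that $\varphi_{j-1}$ is given, and let $v\notin S_0$. If
  $v\in\Sigma_1\cup\dots\cup\Sigma_{j-1}$, then $\varphi_{j-1}(I_v)\le R$ by (a).
  Otherwise $\varphi_{j-1}(I_v)$ is an $\ell$-group by (c). A $q_j$-subgroup of $R$
  which normalizes $A_j$ centralizes it. So in both cases the image of $I_v$ in
  $\Aut(A_j)$ has order prime to $q_j$. Proposition \ref{prop:layer}, applied to
  $\varphi_{j-1}$, $S_j$ and $\Sigma_j$, gives a cocycle $f$ with values in $A_j$.
  Then $\varphi_j:=f\varphi_{j-1}$ satisfies (a), (b) and (c). Its image contains
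  $f(\ker\varphi_{j-1})=A_j$ and is therefore $G_j$.

  The sets $\Sigma_j$ do not depend on $\varphi_0$, so
  $D(\varphi_r)\ll D(\varphi_0)$ by (c). Since $\varphi_0\equiv\pi\bmod P$ and
  $P\cap R=1$, condition (a) shows that $\varphi_r$ determines $\varphi_0$. By
  \eqref{eq:Z} it remains to count the twists $\varphi_0$. For (1) we use
  Proposition \ref{prop:abelian}. Each orbit there lies in a single $k$-conjugacy
  class of $G$, so there are at least $b$ orbits. For (2) we use Proposition
  \ref{prop:meta}, where $Q\le P$.
\end{proof}

By Shafarevich's theorem \cite[\S9.6]{NSW}, every finite solvable group occurs as
a Galois group over $k$. So for solvable $G$ the hypothesis on $U$ always holds,
and we obtain our two main results.

\begin{theorem}\label{thm:A}
  Let $k$ be a number field and $1\ne G\le S_n$ a solvable transitive group with
  abelian Sylow subgroups. Then
  $$Z(k,G;x)\gg x^{a(G)}.$$
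  If all elements of minimal index have the same order, in particular if $G$ is
  regular, then
  $$Z(k,G;x)\gg x^{a(G)}\log(x)^{b(k,G)-1}.$$
\end{theorem}
\begin{proof}
  Let $\ell$ be the order of an element of minimal index. By Lemma \ref{lem:base},
  a Sylow $\ell$-subgroup $P$ of $G$ is normal in an $\ell$-base. Every conjugacy
  class of elements of order $\ell$ meets $P$. So Theorem \ref{thm:base}(1) applies
  with $\ind(g)=\ind(G)$, and $b$ is the number of $k$-conjugacy classes of minimal
  index and order $\ell$. In the regular representation an element of order $e$ has
  index $|G|(1-1/e)$, so the index determines the order.
\end{proof}

\begin{theorem}\label{thm:all}
  Let $k$ be a number field and $1\ne G\le S_n$ any solvable transitive group. Let
  $p$ be the smallest prime divisor of $|G|$ and
  $\theta=\max\{1/2,(1-1/p)(1-2/p)\}$. Then for some constant $C=C(k,G)$,
  $$Z(k,G;x)\gg x^{\theta a(G)}\log(x)^{-C}.$$
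\end{theorem}
\begin{proof}
  Apply Theorem \ref{thm:base}(2) with $U=G$, with $g$ the element from Lemma
  \ref{lem:index}, and with $P$ its normal closure.
\end{proof}

Malle's exponent is also reached for many groups with nonabelian Sylow subgroups.

\begin{corollary}\label{cor:regular}
  Let $G\ne1$ be a solvable group in its regular representation. Assume that its
  Sylow subgroups are abelian for all prime divisors of $|G|$ other than the
  smallest one. Then $Z(k,G;x)\gg x^{a(G)}$.
\end{corollary}
\begin{proof}
  Let $\ell$ be the smallest prime divisor. All elements of order $\ell$ have
  minimal index. Apply Theorem \ref{thm:base}(1) to the center of the group $P$ in
  Lemma \ref{lem:base}.
\end{proof}

\begin{corollary}\label{cor:cyclic}
  Let $1\ne G\le S_n$ be transitive with cyclic commutator subgroup, for instance
  metacyclic. Then $Z(k,G;x)\gg x^{a(G)}\log(x)^{-C}$ for some $C$.
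\end{corollary}
\begin{proof}
  Let $g$ have minimal index and order $\ell$, and let $P$ be a Sylow
  $\ell$-subgroup containing $g$. Let $R$ be the prime-to-$\ell$ part of $[G,G]$.
  Then $RP=[G,G]P$ is normal, so $G=RN_G(P)$ by the Frattini argument. Taking the
  Sylow subgroups of $R$ as the $A_j$ shows that $N_G(P)$ is an $\ell$-base. Since
  $P$ is metabelian, Theorem \ref{thm:base}(2) applies.
\end{proof}

The cancellation in Proposition \ref{prop:layer} rests on the fact that the
maximal submodule $qA$ is also a quotient of $A$. For more general layers over a
varying field we cannot compare the two dual Selmer groups. This is where our
argument stops short of the exponent $a(G)$ for all solvable groups.

\begin{thebibliography}{99}
\bibitem{Al1} B.~Alberts, \emph{The weak form of Malle's conjecture and solvable
  groups}, Res. Number Theory 6 (2020).
\bibitem{Al2} B.~Alberts, \emph{Statistics of the first Galois cohomology group:
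  a refinement of Malle's conjecture}, Algebra Number Theory 15 (2021).
\bibitem{ALOWW} B.~Alberts, R.~J. Lemke Oliver, J.~Wang and M.~M. Wood,
  \emph{Inductive methods for counting number fields}, arXiv:2501.18574.
\bibitem{AlOD} B.~Alberts and E.~O'Dorney, \emph{Harmonic analysis and statistics
  of the first Galois cohomology group}, arXiv:2102.11223.
\bibitem{DDT} H.~Darmon, F.~Diamond and R.~Taylor, \emph{Fermat's last theorem},
  in: Current Developments in Mathematics 1995, International Press.
\bibitem{Hu} B.~Huppert, \emph{Endliche Gruppen I}, Springer, 1967.
\bibitem{Kl1} J.~Kl\"uners, \emph{A counterexample to Malle's conjecture on the
  asymptotics of discriminants}, C. R. Math. Acad. Sci. Paris 340 (2005).
\bibitem{Kl2} J.~Kl\"uners, \emph{Asymptotics of number fields and the
  Cohen--Lenstra heuristics}, J. Th\'eor. Nombres Bordeaux 18 (2006).
\bibitem{Kl3} J.~Kl\"uners, \emph{The distribution of number fields with wreath
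  products as Galois groups}, Int. J. Number Theory 8 (2012).
\bibitem{KlMa} J.~Kl\"uners and G.~Malle, \emph{Counting nilpotent Galois
  extensions}, J. Reine Angew. Math. 572 (2004).
\bibitem{LOS} R.~J. Lemke Oliver and A.~Smith, \emph{Faithful Artin induction and
  the Chebotarev density theorem}, arXiv:2405.08383.
\bibitem{LoPa} D.~Loughran and R.~Paterson, \emph{Lower bounds for counting
  $A_4$-quartic fields}, preprint, 2025.
\bibitem{Ma1} G.~Malle, \emph{On the distribution of Galois groups}, J. Number
  Theory 92 (2002).
\bibitem{Ma2} G.~Malle, \emph{On the distribution of Galois groups, II},
  Experiment. Math. 13 (2004).
\bibitem{Nek} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).
\bibitem{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number
  fields}, 2nd ed., Springer, 2008.
\end{thebibliography}

\end{document}
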